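\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thrm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{corr}{Corollary}
\newtheorem{defi}{Definition}
\newcommand{\obs}{\medskip\noindent{\bf Remark. }}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ab}{\mathfrak{a}}
\newcommand{\aff}{\mathfrak{aff}}
\newcommand{\sld}{\mathfrak{sl}_2}
\newcommand{\so}{\mathfrak{so}(3,\CC)}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Compact complex conformal 3-manifolds]{On the Cotton--York tensor of a
compact complex conformal 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS classification: 53C18, 32J17, 53C56.}

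\begin{abstract}
We classify the non-flat holomorphic conformal structures on compact complex
3-manifolds, with no K\"ahler assumption. Up to a finite covering, either the
structure comes from a holomorphic Riemannian metric, or the manifold is a
bundle of null complex tori over a curve of genus at least 2. We construct
such bundles from Shimura curves. They are nowhere locally homogeneous, and
they admit no flat conformal structure. The classification has two parts:
negative Kodaira dimension forces conformal flatness, and in non-negative
Kodaira dimension we list all conformal structures, flat or not.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Complex 3-manifolds with a holomorphic conformal structure occur in twistor
theory as the conformal infinities of self-dual 4-manifolds \cite{leb}. Their
local invariant is the Cotton--York tensor. Belgun \cite{bel} identified it
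with the normal derivative of the ambient Weyl tensor, and he proved that it
vanishes as soon as one null-geodesic is a rational curve. We ask here what
happens to this tensor when the manifold itself is compact.

This is part of the classification problem begun by Kobayashi and Ochiai
\cite{ko}, who treated all compact surfaces and all K\"ahler--Einstein
manifolds. Later work has mostly concerned projective manifolds \cite{ye},
\cite{hm}, \cite{jr3}, \cite{cm}; see \cite{dm} for algebraic dimension zero.
In dimension 3 two cases are understood. Jahnke and Radloff \cite{jr2} showed
that a \emph{projective} conformal 3-manifold is conformally flat, and that it
is the quadric, a finite quotient of an abelian variety, or a quotient of the
Lie ball. If the conformal class contains a global \emph{holomorphic Riemannian
metric}, this metric is locally homogeneous (Dumitrescu \cite{d1}), and a
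finite covering carries a metric of constant curvature (Dumitrescu and Zeghib
\cite{dz}). As far as we know, all the compact examples found until now in
dimension 3 are locally homogeneous.

We show that there is one more family, and only one. Its members, which we call
\emph{null torus bundles}, are bundles of complex 2-tori over a curve of genus
at least 2, with a translation-invariant conformal structure that degenerates
on the fibres. Our main result (Corollary \ref{main}) is the following:
\begin{quote}
\emph{A holomorphic conformal structure on a compact complex 3-manifold is
flat, or else a finite unramified covering is either a holomorphic Riemannian
manifold or a null torus bundle.}
\end{quote}
It combines two theorems. If the Kodaira dimension is non-negative, the only
possibilities, including the flat ones, are these two classes and the quotients
of the Lie ball (Theorem \ref{t1}). If the Kodaira dimension is negative, the
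structure is flat (Theorem \ref{t2}). We do not list the flat structures of
negative Kodaira dimension, which belong to the theory of Kleinian groups (see
Section \ref{ss73}).

Null torus bundles exist: we obtain one from any holomorphic 1-form with simple
zeros on a compact Shimura curve (Theorem \ref{t3}). They are not locally
homogeneous on any open set, and none of their finite coverings has a flat
conformal structure. Thus neither the flatness theorem of \cite{jr2} nor the
theorems of \cite{d1}, \cite{dz} extend to all compact conformal 3-manifolds.

We start, as in \cite{d1} and \cite{d2}, from Gromov's principle \cite{gr} that
a rigid structure has either many invariant meromorphic functions or many local
Killing fields. The main difficulty is that the metrics attached to a conformal
structure degenerate along divisors. We control these divisors by the residue
theorem, by the Bogomolov--Sommese vanishing theorem, and by the fact that a
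non-zero holomorphic form of top degree is never exact on a Zariski open set.

Section \ref{s2} collects the global tools, and Section \ref{s3} the local
normal forms. In Section \ref{s4} we exclude two small Killing algebras.
Theorems \ref{t1} and \ref{t2} are proved in Sections \ref{s5} and \ref{s6},
and the examples are constructed in Section \ref{s7}.

\section{Preliminaries}\label{s2}

Throughout, $X$ is a compact connected complex 3-manifold, and $\kappa(X)$ is
its Kodaira dimension. Objects are holomorphic unless we say otherwise. A
\emph{flat} line bundle is one given by constant transition functions, not
necessarily unitary.

\subsection{Conformal complex 3-manifolds}
A conformal structure is an everywhere non-degenerate section $c$ of
$S^2T^*X\otimes N$, where $N$ is a line bundle. Then $N^3\simeq K_X^{-2}$, so
$H:=K_X\otimes N$ satisfies $N\simeq H^{-2}$ and $K_X\simeq H^3$. A plane or a
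surface is \emph{null} if $c$ degenerates on it. If $\ell\subset TX$ is a
bundle of isotropic (or null) lines, we set
$\nu:=(TX/\ell^\perp)^*\subset T^*X$, and we have
\begin{equation}\label{flag}
\nu\simeq\ell\otimes H^2,\qquad \ell^\perp/\ell\simeq H^{-1}.
\end{equation}

The Cotton--York tensor $C$ is a conformally invariant section of
$$T^*X\otimes\Lambda^2T^*X\simeq\mathrm{End}(TX)\otimes K_X .$$
It is self-adjoint and trace-free, and it vanishes iff $c$ is flat. The traces
$\tr C^2$ and $\tr C^3$ are pluricanonical forms.

We need its value on a unimodular Lie group with a left-invariant metric $g$.
Following Milnor \cite{mil}, write $[x,y]=Q(x\times y)$ with $Q$ self-adjoint.
If $Q$ has an orthonormal eigenbasis $e_i$ with eigenvalues $q_i$, then
$\nabla_{e_i}=(\frac12\tr Q-q_i)\,e_i\times$. It follows that, up to a
universal non-zero factor,
\begin{equation}\label{milnor}
Ce_1=\big(q_1^2(2q_1-q_2-q_3)-(q_2+q_3)(q_2-q_3)^2\big)e_1 ,
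\end{equation}
and cyclically. This expresses $C$ as a polynomial in $Q$ and the $\tr Q^i$,
which by continuity is valid for every self-adjoint $Q$. If $Q$ is invertible,
$g$ is a constant multiple of $\beta(Q\,\cdot,\cdot)$, where $\beta$ denotes
the Killing form.

\medskip\noindent{\bf Convention.} We work with a pair $(c,\Phi)$, in one of
two situations.

{\bf (A)} \emph{$\Phi=s$ is a non-zero section of $H^k$, $k>0$, whose zero
divisor $D$ is not empty.} Then $g_s:=s^{2/k}c$ is a metric on
$X\smallsetminus D$ with volume form $\omega_s:=s^{3/k}$. Both are defined up
to roots of unity, and both tend to zero along $D$.

{\bf (B)} \emph{$\kappa(X)=-\infty$, and $\Phi=C$ is not identically zero.}
Then $C$ is nilpotent. The image of its last non-zero power is a null line
$\ell$, and $C$ is strictly triangular for the flag $\ell\subset\ell^\perp$.
We extend $\ell$ to a saturated invertible subsheaf of $TX$, which is a
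subbundle outside codimension 2. By (\ref{flag}), $C$ induces a non-zero
section of
\begin{equation}\label{types}
\nu^2\otimes H\ \text{ if $C$ has rank 1},\qquad
\nu\otimes H^2\ \text{ if $C$ has rank 2}.
\end{equation}

\subsection{Local Killing fields}\label{ss22}
A \emph{Killing field} is a local vector field preserving $c$ and $\Phi$. In
case (B) this is any conformal field. We use the following known facts; see
\cite{am}, \cite{gr}, and \cite{d2}, \cite{pe} for their formulation with
Cartan connections.

Killing fields are determined by their 2-jets, and they form a local system
$\kk$ of Lie algebras on the whole of $X$. We write $\kk_p$ for the subalgebra
of fields vanishing at $p$, and $d$ for the dimension of the generic orbits.
Let $\mathcal G\to X$ be the Cartan bundle of $c$, with structure group
$P=CO(3,\CC)\ltimes\CC^3$. The curvature and $\Phi$, with sufficiently many
derivatives, form an equivariant holomorphic map $\varrho:\mathcal G\to V$ to a
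finite-dimensional algebraic $P$-module, and $\varrho$ is invariant under
$\kk$. Outside a proper analytic subset of $X$, the orbits of $\kk$ are locally
the level sets of the induced map $X\to V/P$, and the germs of automorphisms
fixing a point $p$ form an algebraic group with Lie algebra $\kk_p$.

By Rosenlicht's theorem, the $P$-invariant rational functions on the Zariski
closure of $\varrho(\mathcal G)$ separate the generic orbits. After Stein
factorization they give a $\kk$-invariant meromorphic map
$$f:X\dashrightarrow S,\qquad \dim S=3-d,$$
with connected general fibre, onto a smooth projective variety. Let $Y$ be the
canonical resolution of the graph of $f$. Then $f:Y\to S$ is holomorphic, and
the Killing fields lift holomorphically to $Y$. We write $F\subset Y$ for a
general fibre. It is a compact manifold on which $\kk$ has an open orbit.

If $d=0$, then $X$ is Moishezon. A Moishezon manifold with a holomorphic Cartan
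geometry is projective \cite[Corollary 2]{bm}. By the theorem of \cite{jr2}
quoted in the Introduction, $c$ is then flat. Hence:
\begin{equation}\label{d0}
\text{if $d=0$, we are in case (A), and $X$ is a quotient of the Lie ball.}
\end{equation}

\subsection{Twisted functions and volume forms}
A \emph{twisted function} is a multivalued function $y\not\equiv0$, some power
of which is a holomorphic section of a flat line bundle. On a non-K\"ahler
manifold it may have zeros.

\begin{lem}\label{twisted}
If a twisted function $y$ is locally constant on the general fibres of $f$,
then it has no zeros.
\end{lem}

\begin{proof}
The closed form $dy/y$ on $Y$ has simple poles, with positive residues, along
the zeros of $y$. Over a Zariski open subset of $S$ it equals $f^*\alpha$, for
a closed form $\alpha$. Above a general point of a prime divisor
$\Delta_i\subset S$ there is a polydisc in $Y$ on which $f$ has the form
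\begin{equation}\label{disc}
(z,w)\longmapsto(z^m,w).
\end{equation}
Therefore $\alpha$ has at most a simple pole along $\Delta_i$, with residue
$r_i\geq0$. By the residue theorem $\sum r_i[\Delta_i]=0$ in $H^2(S,\CC)$. As
$S$ is projective, all the $r_i$ vanish. So $\alpha$ and $dy/y$ are
holomorphic.
\end{proof}

\begin{lem}\label{exact}
Let $\omega$ be a holomorphic $n$-form on a compact connected complex
$n$-manifold $Z$. If $\omega$ has a smooth primitive on the complement of a
proper analytic subset $E$, then $\omega=0$.
\end{lem}

\begin{proof}
After blowing up, $E$ is a divisor with simple normal crossings. The class of
$\omega$ comes from $H^n(Z,Z\smallsetminus E;\CC)\simeq H_n(E,\CC)$. So it is
Poincar\'e dual to a cycle $\gamma$ made of smooth simplices, each lying in a
component of $E$. The form $\bar\omega$ restricts to zero on these components,
hence $\int_Z\omega\wedge\bar\omega=\pm\int_\gamma\bar\omega=0$.
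\end{proof}

We will also apply this to finitely-valued forms. A finite covering of the
complement of an analytic subset extends to a compact branched covering, by the
Grauert--Remmert theorem. On a resolution of the latter, a locally bounded form
such as $\omega_s$ is holomorphic.

\section{Killing fields and the Cotton--York tensor}\label{s3}

\subsection{Zeros of Killing fields}
The next lemma is a holomorphic version of well-known flatness criteria for
conformal fields with a zero; compare \cite{fm1}.

\begin{lem}\label{zeros}
Let $\xi\in\kk_p$ be non-zero, with linear part $A$ at $p$. Then $A\neq0$, and
if $A$ is not invertible, then $A\in\so$. Consequently:

(i) No non-zero Killing field vanishes on a surface, and a non-zero null
Killing field vanishes nowhere.

(ii) Two linearly independent Killing fields do not vanish on a common curve,
and their values at a generic point are independent.

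(iii) If $d=2$, then $\dim\kk\leq3$. If moreover $\kk\simeq\sld$, then $\kk_p$
is a Cartan subalgebra for generic $p$, and it acts on $T_pX$ by non-nilpotent
elements of $\so$.
\end{lem}

\begin{proof}
We view $\Phi$ as a covariant tensor, replacing $s$ by the section $s^3$ of
$K_X^k$. Let $\Phi_0$ be its lowest non-zero Taylor term at $p$. It is
preserved by the lowest Taylor term of $\xi$.

If $A=0$, the latter term is a special conformal field of the flat metric
$c_p$. The inversion $z\mapsto z/c_p(z,z)$ turns it into a constant field. It
turns $\Phi_0$ into a rational tensor whose poles lie on the null cone and whose
weight under dilations is negative. No translation preserves the cone, so this
tensor has no poles. But a polynomial covariant tensor has positive weight, a
contradiction.

The eigenvalues of $A$ are $b$ and $b\pm b'$, where $A-b\in\so$. If $A$ is
singular and $b\ne0$, they are $0,b,2b$. All the eigenvalues of the Lie
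derivative along $A$, on polynomial sections of $T^*\otimes\Lambda^2T^*$ or of
$K^k$, are then positive multiples of $b$. This contradicts the invariance of
$\Phi_0$.

Thus $A$ has rank at least 2. This gives (i), because the linear part of a null
field has isotropic image. The stabilizer in $\so$ of a non-zero vector or
covector has dimension 1. Applied to the tangent of a curve, this gives the
first part of (ii). Applied to $df$, it gives $\dim\kk_p\le1$ at generic points
when $d=2$. If $\xi$ and $\varphi\xi$ are both conformal, the symmetric product
of $d\varphi$ and $c(\xi,\cdot)$ is a multiple of $c$ of rank at most 2, so
$\varphi$ is constant. This completes (ii).

Finally, let $d=2$ and $\kk\simeq\sld$. By (i), the local map
$p\mapsto\kk_p\in\mathbb P(\kk)$ has fibres of dimension at most 1, so its
generic value is semisimple. It acts with non-zero eigenvalues on
$\kk/\kk_p\subset T_pX$.
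\end{proof}

\subsection{Null Killing fields}

\begin{lem}\label{pp}
Let $\xi\neq0$ be a null Killing field. Near every point there are coordinates
in which $\xi=\pd_v$ and $c$ is represented by
\begin{equation}\label{wave}
2\,du\,dv+dx^2+h(u,x)\,du^2 .
\end{equation}
Put $h_j:=\pd_x^jh$ and $\ell:=\CC\xi$. Then $C$ is a non-zero constant
multiple of $h_3\,du\otimes(du\wedge dx)$. For $j\geq3$, the section
$h_j\,du^2dx^{j-2}$ of $\nu^2\otimes H^{j-2}$ depends neither on the chart nor
on the scale of $\xi$. If $c$ is flat, we can take $h=0$, and two such charts
satisfy
\begin{equation}\label{jacobi}
\tilde u=\frac{\alpha u+\alpha'}{\gamma u+\gamma'},\qquad
\tilde x=\frac{\lambda x+a+bu}{\gamma u+\gamma'},
\end{equation}
with constant coefficients.
\end{lem}

\begin{proof}
This is the classical Brinkmann form. The field $\xi$ has no zeros, so we can
choose a local $\xi$-invariant metric in $c$. Then $\xi$ annihilates
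$\xi^\flat$ and $d\xi^\flat$, so $\xi^\flat\wedge d\xi^\flat=0$. After a
$\xi$-invariant rescaling, $\xi^\flat=du$. Changes of $x$ and $v$ now give
(\ref{wave}). The Ricci tensor of this metric is $-\frac12h_2\,du^2$, which
gives $C$.

Consider a second chart, for $\lambda^{-2}\xi$. Comparing coefficients, we find
$\tilde u=\varphi(u)$ and $\tilde x=\lambda\sqrt{\varphi'}\,(x+a(u))$. Moreover
$\tilde v-\lambda^2v$ and $\varphi'^2\tilde h-\lambda^2\varphi'h$ are
polynomials in $x$ of degree at most 2, which proves the assertion on $h_j$.
The leading coefficient of the last polynomial is a non-vanishing multiple of
the Schwarzian derivative of $\varphi$. When this vanishes, the next one is a
non-vanishing multiple of $a''$. The constant term can be changed at will by
adding a function of $u$ to $\tilde v$. This proves the last assertion.
\end{proof}

\subsection{Commuting Killing fields}

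\begin{lem}\label{pair}
Let $\ab$ be a 2-dimensional abelian algebra of conformal fields. Near a
generic point there are coordinates in which $\ab=\langle\pd_z,\pd_w\rangle$
and $c$ is represented by one of the following metrics:

(a) $dt^2+\gamma_t$, where $\gamma_t$ is a constant metric of determinant 1 in
$(z,w)$;

(b) $2\,dt\,dz+(dw-\varphi(t)\,dz)^2$, with $\varphi'\ne0$;

(c) $2\,dt\,dz+dw^2$.

\noindent In case (b), $\tr C^2\neq0$. If $C$ is nilpotent and non-zero, then
$c$ has the form (\ref{wave}) with $h=h(x)$ and
$\ab=\langle\pd_u,\pd_v\rangle$.
\end{lem}

Thus the orbits are non-null in case (a). In case (b) they are null, and their
null direction varies in $\mathbb P(\ab)$. In case (c) it is constant.

\begin{proof}
Choose an $\ab$-invariant metric in $c$. The normal forms are obtained by a
rescaling, a $t$-dependent translation of $(z,w)$ and a change of $t$.

In case (b), substitute $t_0+\varepsilon t$, $z/\varepsilon$ and
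$w+\varphi(t_0)z/\varepsilon$ for $t,z,w$. As $\varepsilon\to0$, the metric
converges to $2\,dt\,dz+(dw-\varphi'(t_0)\,t\,dz)^2$. This is a left-invariant
metric on the Heisenberg group with $q_1\neq0$ and $q_2=q_3=0$. By
(\ref{milnor}), $\tr C^2\neq0$ at $t_0$.

Let now $C$ be nilpotent and non-zero, so that we are in case (a). The isometry
$(z,w)\mapsto(-z,-w)$ commutes with $C$, so $\pd_t$ is an eigenvector and
$C\pd_t=0$. The shape operator $\Theta=\frac12\gamma^{-1}\gamma'$ of the orbits
is a trace-free endomorphism of $\ab$, and the tangential part of the Ricci
endomorphism is $-\Theta'$. For an orthonormal frame $e_1,e_2$ of an orbit, the
definition of $C$ shows that $g(C\pd_t,\pd_t)$ is a non-zero constant multiple
of $Ric(\Theta e_1,e_2)-Ric(e_1,\Theta e_2)$. Hence $[\Theta,\Theta']=0$, and
$\Theta$ is a function of $t$ times a constant endomorphism $\Theta_0\ne0$.

If $\Theta_0$ is diagonalizable, the $\gamma_t$ are simultaneously diagonal.
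The reflection in one coordinate is then an orientation-reversing isometry, so
it anticommutes with $C$. The only possible entries of $C$ are therefore
$C_{12}=C_{21}$, and they vanish by nilpotency. So $\Theta_0$ is nilpotent, and
$\gamma_t=2\,du\,dv+h(t)\,du^2$ in suitable linear coordinates.
\end{proof}

\section{Small Killing algebras}\label{s4}

The two propositions of this section hold in both situations (A) and (B).

\begin{prop}\label{d1}
We have $d\neq1$.
\end{prop}

\begin{proof}
Suppose that $d=1$. By Lemma \ref{zeros}, $\kk$ is spanned by one field $\xi$,
which is a section of $TX$ twisted by a flat line bundle. In case (A), $\xi$
must be null, since otherwise $g_s(\xi,\xi)$ would contradict Lemma
\ref{twisted}; we then set $\ell:=\CC\xi$. In case (B) we take the line $\ell$
defined by $C$; if $\xi$ is null, it spans $\ell$ by Lemma \ref{pp}.

Outside codimension 2, $\ell$ reduces $\mathcal G$ to a bundle $\mathcal G'$
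whose structure group is a Borel subgroup of $P$. The characters of this group
correspond to the line bundles $\nu^a\otimes H^b$. Restrict the $P$-invariant
rational functions to the Zariski closure of $\varrho(\mathcal G')$. By the
Lie--Kolchin theorem, finitely many of them have a common denominator which is
a semi-invariant polynomial. Using Hartogs' theorem, we obtain $\xi$-invariant
sections $\phi_0,\phi_1,\phi_2$ of some $\nu^{a_0}\otimes H^{b_0}$ such that
$\phi_1/\phi_0$ and $\phi_2/\phi_0$ are algebraically independent.

Let $\Sigma\subset\Z^2$ be the semigroup of the pairs $(a,b)$ for which some
flat twist of $\nu^a\otimes H^b$ has a non-zero $\xi$-invariant section. If
$\xi$ is null, $\Sigma$ contains $\pm(1,-2)$ by (\ref{flag}), and it contains
$(0,k)$ or $(2,1)$. If $\xi$ is not null, $\Sigma$ contains $(0,-2)$, given by
$c(\xi,\xi)$, and it contains $(2,1)$ or $(1,2)$ by (\ref{types}). In all
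cases $(1,0)$ is interior to the convex cone spanned by $\Sigma$.

Suppose first that $\xi\notin\ell^\perp$. Then $(-1,0)\in\Sigma$, and the cone
is the whole plane. So for some $n>0$ the $\phi_i^n$, multiplied by a common
section, become $\xi$-invariant twisted functions. They have no zeros by Lemma
\ref{twisted}, so their ratios are constant, a contradiction.

Hence $\xi\in\ell^\perp$. In the same way we obtain $\xi$-invariant sections
$\psi_0,\psi_1,\psi_2$ of $\nu^j\otimes M\subset S^jT^*X\otimes M$, with $j>0$
and $M$ flat, whose ratios are algebraically independent. After changing the
models, $f:Y\to S$ is a submersion over the complement of a simple normal
crossing divisor $\Delta$. Since $\nu$ annihilates $\xi$, the $\psi_i$ take
values there in $f^*S^jT^*S\otimes M$. Their coefficients in a frame pulled
back from $S$ are parallel along the fibres. So $M$ has trivial monodromy on
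the fibres, and $M$ and the $\psi_i$ descend to $S\smallsetminus\Delta$.

The polydiscs (\ref{disc}) show that the monodromy of $M$ around each component
of $\Delta$ is finite. After taking a power, $M$ extends to a flat bundle on
$S$. The same polydiscs show that the $\psi_i$ extend to sections of
$S^j\Omega^1_S(\log\Delta)\otimes M$. They lie in $\mathcal N^j\otimes M$,
where $\mathcal N\subset\Omega^1_S(\log\Delta)$ is the saturated invertible
subsheaf defined by $\nu$. As $M$ is numerically trivial, $\mathcal N$ is big.
But by the Bogomolov--Sommese theorem \cite[Corollary 6.9]{ev}, an invertible
subsheaf of $\Omega^1_S(\log\Delta)$ has Iitaka dimension at most 1.
\end{proof}

\begin{prop}\label{noaff}
The algebra $\kk$ is not the 2-dimensional non-abelian algebra $\aff$.
\end{prop}

\begin{proof}
Suppose that $\kk=\langle\xi_1,\xi_2\rangle$ with $[\xi_1,\xi_2]=\xi_2$. Then
$d=2$, and $\kk$ acts locally freely on a Zariski open subset of the surface
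$F$. The local $\kk$-invariant 1-forms there have a basis $\sigma_1,\sigma_2$
with
$$\sigma_1(\xi_1)=1,\quad\sigma_1(\xi_2)=0,\quad d\sigma_1=0,\quad
d\sigma_2=\sigma_1\wedge\sigma_2=:\omega .$$
Their monodromy along a loop is induced by a germ of automorphism fixing the
base point, obtained by composing local flows along the loop. The group of such
germs is algebraic of dimension zero, hence finite. So the $\sigma_i$ are
single-valued on a Zariski open subset of a smooth compact surface $F'$ which
is generically finite over $F$. We show that $\omega$ is holomorphic on $F'$.
This contradicts Lemma \ref{exact}.

In case (A), $\omega$ is a constant multiple of the bounded form $\omega_s/df$,
and we are done.

In case (B), pull back the covariant tensor $C$ to $Y$. As the normal bundle of
$F$ is trivial, we get a holomorphic section of
$\mathrm{End}(TY)|_F\otimes K_F$.

Suppose that it does not preserve $TF$. Its component from $TF$ to the normal
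bundle is then a holomorphic invariant tensor $\sigma\otimes\omega\neq0$. If
$\sigma\in\CC\sigma_1$, contraction with $\xi_1$ shows that $\omega$ is
holomorphic. Otherwise we may take $\sigma=\sigma_2$, up to a constant.
Evaluation on $(\xi_2,\xi_1,\xi_2)$ shows that $\omega(\xi_1,\xi_2)^2$ is
holomorphic, so $\omega$ and $\sigma_2$ are meromorphic on $F'$. Along any
curve of $F'$ we have
$$\ord\sigma_2+\ord\omega\geq0,\qquad \ord\omega\geq\ord\sigma_2-1 .$$
Hence the integer $\ord\omega$ is at least $-\frac12$, and $\omega$ is
holomorphic.

Suppose now that $C$ preserves $TF$. Then $\ell\subset TF$. If $C|_{TF}\neq0$,
it is a nilpotent section of
$\mathrm{End}(TF)\otimes K_F\simeq T^*F\otimes T^*F$, so it has the form
$\sigma\otimes\sigma$. If $C|_{TF}=0$, then $C$ induces a non-zero section
$\sigma$ of $TF\otimes K_F\simeq T^*F$. In both cases $\sigma$ is an invariant
1-form with kernel $\ell$, holomorphic on $F'$. If $\sigma\notin\CC\sigma_1$,
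then $\omega$ is a multiple of $d\sigma$. If $\sigma\in\CC\sigma_1$, then
$\xi_2$ is null, so it has no zeros. Since $\sigma_1$ is holomorphic, $\xi_1$
and $\xi_2$ are then independent at every point of $F$, and all invariant forms
extend holomorphically.
\end{proof}

\section{Conformal 3-manifolds of non-negative Kodaira dimension}\label{s5}

Let $X\to B$ be a holomorphic fibre bundle over a compact curve, whose fibre is
a torus $\T=\CC^2/\Lambda$. Its transition functions have locally constant
linear parts. So the infinitesimal translations of $\T$ form a local system
$\ab$ of vertical vector fields. We write $E\to B$ for the corresponding flat
vector bundle.

\begin{defi}
A {\rm null torus bundle} is such a fibre bundle over a curve of genus at least
2, together with an $\ab$-invariant conformal structure for which the fibres
are null.
\end{defi}

Its canonical bundle is the pull-back of $K_B\otimes(\det E)^{-1}$, so its
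Kodaira dimension is 1.

\begin{thrm}\label{t1}
Let $(X,c)$ be a compact complex conformal 3-manifold with $\kappa(X)\geq0$.
Then one of the following holds:

(i) $\kappa(X)=0$, and on a finite unramified covering $c$ is represented by a
holomorphic Riemannian metric;

(ii) $\kappa(X)=1$, and a finite unramified covering of $(X,c)$ is a null torus
bundle;

(iii) $\kappa(X)=3$, $X$ is a quotient of the Lie ball, and $c$ is flat.
\end{thrm}

For the proof, choose a non-zero section $s$ of some $H^k$, $k>0$. If it has no
zeros, $H$ is a torsion bundle and we get (i). So we place ourselves in
situation (A). If $d=0$ we get (iii) by (\ref{d0}), and $d=1$ is excluded by
Proposition \ref{d1}. It remains to treat $d=3$ and $d=2$.

\subsection{Open orbits}
We compare $\omega_s$ with the cohomology of $\kk$, as is done for closed
locally homogeneous manifolds in \cite{kon}. Here it is the divisor $D$ that
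forces the cohomology class to vanish.

\begin{prop}\label{d3}
In situation (A) we have $d\neq3$.
\end{prop}

\begin{proof}
Suppose that $\kk$ is transitive on a Zariski open subset of
$X\smallsetminus D$. Let $U$ be a connected finite covering of this subset on
which $s^{1/k}$ is single-valued. Then $g_s$ is a locally homogeneous metric on
$U$, with Killing algebra $\kk$.

Near a smooth point of $D=\{u=0\}$ we have $g_s=u^{2m}g$, where $g$ is a
holomorphic metric and $m>0$ is rational. The trace-free Ricci tensor of $g_s$
is the trace-free part of $(m+m^2)\,du^2/u^2$, up to terms with at most a
simple pole. So it is not zero, and its stabilizer in $\so$ has dimension at
most 1.

Fix $o\in U$, and let $R\to U$ be the principal bundle of germs of isometries
with source $o$. After passing to a further finite covering and to a component
of $R$, its structure group $I$ is connected. So $I$ is trivial, a unipotent
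group $\CC$, or a rotation group $\CC^*$. For $p\in U$ define
$\omega_p\in\Lambda^3\kk^*$ by
$$\omega_p(\xi,\eta,\zeta):=\omega_s(\xi(p),\eta(p),\zeta(p)).$$
The Maurer--Cartan form of $R$ embeds the complex $\Lambda^\bullet\kk^*$ in the
de Rham complex of $R$, and it sends $\omega_o$ to the pull-back of $\omega_s$.
In particular $\omega_o$ is a cocycle.

Let $p$ move from $o$ along a path which ends on $D$, and continue $\kk$ along
this path. Then $\omega_p$ stays in the orbit of $\omega_o$ under the inner
automorphisms of $\kk$. It tends to zero, because the Killing fields are
holomorphic across $D$. Hence
\begin{equation}\label{closure}
0\ \text{ lies in the closure of the orbit of }\ \omega_o .
\end{equation}
Inner automorphisms act trivially on $H^3(\kk)$, so $\omega_o$ is a coboundary,
and $\omega_s$ is exact on $R$. If $I$ is contractible, $R$ has a smooth
section. Then $\omega_s$ is exact on $U$, against Lemma \ref{exact}.

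Let finally $I\simeq\CC^*$, so that $\dim\kk=4$. The rotation axes define an
invariant vector field $e$ on $U$. Its divergence is constant, and it is zero
by Lemma \ref{exact} applied to $d(i_e\omega_s)$. Up to sign this divergence is
$\tr\ad\zeta$, where $\zeta\in\kk$ commutes with $\kk_o$ and $\zeta(o)=e(o)$.
The character $\tr\ad$ also vanishes on $\kk_o$ and on its two non-zero weight
spaces, so $\kk$ is unimodular. Therefore $\Lambda^3\kk^*\simeq\kk$
equivariantly, and $\omega_o$ corresponds to a generator of $\kk_o$. The
Killing form does not vanish on this generator, which contradicts
(\ref{closure}).
\end{proof}

\subsection{Two-dimensional orbits}
Let $d=2$, so that $S$ is a curve. By Lemma \ref{zeros} and Proposition
\ref{noaff}, $\kk$ is either abelian of dimension 2, or of dimension 3.

Suppose that $\kk\simeq\sld$. At a generic point $p$, the form
$g_s(\xi,\eta)$ on $\kk$ has kernel $\kk_p$ and pairs the two root spaces
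non-trivially, by Lemma \ref{zeros}(iii). Its trace with respect to the Killing
form is therefore non-zero. A power of this trace is a holomorphic function on
$X$ which vanishes on $D$, and this is impossible.

So $\kk$ is solvable. It is not abelian of dimension 3, because $\kk_p$ would
then vanish on the whole orbit of $p$. Suppose that it is the Heisenberg
algebra. Then the generic isotropy acts on $T_pX$ by a nilpotent element of
$\so$. The only invariant plane of this element is null, and its kernel is the
null line of that plane. So the orbits are null, and their null direction is
spanned by the centre of $\kk$. Any abelian plane in $\kk$ is then of type (c)
in Lemma \ref{pair}. In the remaining cases the nilradical $\ab$ of $\kk$ is
abelian of dimension 2, and it is invariant under monodromy. We now go through
the three types.

\medskip\noindent{\bf Type (a) is impossible.} For a basis $\xi_1,\xi_2$ of
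$\ab$, the determinant $\det g_s(\xi_i,\xi_j)$ is an $\ab$-invariant twisted
function vanishing on $D$. This contradicts Lemma \ref{twisted}.

\medskip\noindent{\bf Type (c) is impossible.} Here $c$ is flat, and there is a
null Killing field $\xi$, unique up to scale, such that the fibres of $f$ are
tangent to $\xi^\perp$. We use the charts of Lemma \ref{pp} with $h=0$. In them
$s=s_0(u)\,dx^k$, and $f$ is a function of $u$. So $f$ is holomorphic, and
(\ref{jacobi}) gives a projective structure on the orbifold $S$, whose cone
points correspond to the multiple fibres. Such an orbifold is finitely covered
by a smooth curve. After a finite unramified covering of $X$, we may thus
assume that $f$ is a submersion.

The holonomy along a fibre fixes $u$ and preserves $s$, so it multiplies $dx$
by $k$-th roots of unity. On the covering $F_u$ of the fibre defined by this
character, the holonomy has the form
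$$(x,v)\longmapsto\big(x+a+bu,\ v-bx-\tfrac12b^2u+\mathrm{const}\big).$$
Here $a,b$ are homomorphisms from $\pi_1(F_u)$ to $\CC$, locally independent of
$u$, and $a+bu$ is the cohomology class of the holomorphic form $dx$. This
class is not zero. Since $dx\wedge dv$ trivializes its canonical bundle, $F_u$
is a torus or a primary Kodaira surface \cite{bhpv}.

We claim that $a$ and $b$ are linearly dependent. The commutator of two
holonomy maps translates $v$ by $\pm(ab'-a'b)$, which proves the claim for a
torus. On a Kodaira surface, $dx$ comes from the elliptic base curve, whose
period lattice is the image of $a+bu$. If $a,b$ were independent, the
$j$-invariant of this curve would be a non-constant holomorphic function on the
compact curve $S$. This proves the claim.

So $a+bu$ vanishes at a unique point $u_0\in\CC\mathbb P^1$, with $u_0=\infty$
if $b=0$. This point is compatible with the changes (\ref{jacobi}), and it is
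not a value of $u$. We keep only the charts with $u_0=\infty$. Between them
$\gamma=0$ in (\ref{jacobi}), so $dx$ is a flat frame of $H$. Then $s_0(u)$ is
a twisted function vanishing on $D$, against Lemma \ref{twisted}.

\medskip\noindent{\bf Type (b) gives a null torus bundle.} On a general fibre
$F\subset Y$, the bounded form $\omega_s/df$ takes a locally constant non-zero
value on a basis of $\ab$. So $\ab$ acts locally freely on all of $F$. The
image of $F$ in $X$ is then a single orbit, and it misses the indeterminacy
locus of $f$, which is invariant. An indeterminacy point would lie on the image
of every fibre, so $f$ is holomorphic on $X$.

The monodromy of $\ab$ along $F$ fixes the null directions of all nearby
fibres, so it is scalar. It preserves the value of $\omega_s/df$ up to roots of
unity, so it is finite. Thus $F$ is a compact flat manifold whose linear
holonomy is scalar. An affine map with scalar linear part different from 1 has
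a fixed point. So the monodromy is trivial, and $F=\ab/\Lambda$ is a torus
$\T$.

For $\lambda\in\Lambda$, the time-one flow of $\lambda$ is an isometry of $g_s$
near $F$ which fixes $F$ pointwise. An orthogonal map fixing a null plane
pointwise is the identity. So this flow is the identity near $F$, and the
lattice $\Lambda\subset\ab$ is locally constant on the base.

Let $W\subset X$ be the preimage of a small disc around any point of $S$. The
monodromy of $\ab$ on $W$ is generated by a loop around the central fibre. It
is finite, as a disc transverse to this fibre shows. On the corresponding
finite covering of $W$, the fields of $\ab$ are complete and $\Lambda$ acts
trivially, so $\T$ acts. A compact connected complex group with a fixed point
acts trivially, so all stabilizers are finite. Hence $\ab$ acts locally freely
on $X$, each fibre of $f$ is a single orbit, and the multiple fibres make $S$
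an orbifold.

Contracting the pluricanonical form $s^3$ with a basis of $\ab$ gives a
holomorphic section of $K_S^k$, in the orbifold sense, twisted by a flat line
bundle. It vanishes on $f(D)$. So the orbifold $S$ is hyperbolic, and it is
finitely covered by a smooth curve $B$ of genus at least 2. The induced
covering of $X$ is unramified, and it submerses onto $B$. Local sections and
the action of $\T$ trivialize it locally, so it is a null torus bundle. This
completes the proof of Theorem \ref{t1}. \qed

\section{Negative Kodaira dimension and conformal flatness}\label{s6}

\begin{thrm}\label{t2}
Every holomorphic conformal structure on a compact complex 3-manifold $X$ with
$\kappa(X)=-\infty$ is flat.
\end{thrm}

We have to show that situation (B) does not occur. A complex Lie algebra
without 2-dimensional abelian subalgebras is $0$, $\CC$, $\aff$ or $\sld$.
Indeed, a solvable algebra of dimension 3 has a nilradical of dimension at
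least 2, and if $\sld$ is a proper subalgebra, a highest weight vector in a
complement commutes with a root vector. The first three algebras are excluded
by (\ref{d0}) and by Propositions \ref{d1} and \ref{noaff}. Two cases remain.

\subsection{The algebra $\sld$}
Suppose that $\kk\simeq\sld$. A non-nilpotent element of $\so$ commutes with no
non-zero nilpotent endomorphism, so $d=3$ by Lemma \ref{zeros}(iii). Near a
generic point, $c$ is thus represented by a left-invariant metric on
$SL(2,\CC)$, with an invertible operator $Q$.

As $C$ is nilpotent and non-zero, $Q$ is not diagonalizable, so we may assume
$q_2=q_3$. The eigenvalue (\ref{milnor}) is then $2q_1^2(q_1-q_2)$, and it
vanishes. Hence $Q=q+Q_0$, with $q\neq0$ and $Q_0$ nilpotent. Formula
(\ref{milnor}) becomes
$$C=3q^2Q_0+12qQ_0^2 ,$$
which shows that $Q$ is a polynomial in $C$.

On the universal covering of $X$, define a holomorphic map $\hat C$ with values
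in $\mathrm{End}(\kk)$ by $C(\xi,\eta,\zeta)=\beta(\hat C\xi,[\eta,\zeta])$. On
the open orbit, under the evaluation isomorphism $\kk\simeq T_pX$, it is a
constant multiple of the endomorphism $C$. So $Q$ also extends to a holomorphic
map $\hat Q$ with values in $\mathrm{End}(\kk)$, of constant determinant $q^3$.
It follows that everywhere
$$c(\xi,\eta)=\psi\cdot\beta(\hat Q\xi,\eta),\qquad\xi,\eta\in\kk,$$
for a local holomorphic section $\psi$ of $H^{-2}$.

If $\psi$ has no zeros, $\kk$ acts locally freely. Its monodromy has
determinant 1, so $K_X$ is trivial, against $\kappa(X)=-\infty$. Otherwise the
values of $\kk$ are isotropic along the surface $\{\psi=0\}$, so they span at
most a line. Each point of this surface is then a common zero of a Borel
subalgebra. The Borel subalgebras form a projective line, so one of them
vanishes along a curve. This contradicts Lemma \ref{zeros}(ii).

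\subsection{Commuting fields}
Suppose that $\kk$ contains an abelian plane $\ab$. By Lemma \ref{pair}, $\ab$
contains a null field $\xi$. It spans $\ell$, so it is unique up to scale, and
the charts (\ref{wave}) cover $X$. Write $\ab=\langle\xi,\eta\rangle$. Wherever
$c(\xi,\eta)\neq0$, we can choose the chart so that $\eta=\pd_u$ and $h=h(x)$.
We call such charts \emph{adapted}.

The quotient $h_4/h_3$ is a meromorphic section of $H$. Being a logarithmic
derivative in $x$, it has poles only along those components of $\{h_3=0\}$
which are not leaves $u=\mathrm{const}$. As $\kappa(X)=-\infty$, either there
is such a component, or $h_4\equiv0$. The zeros of $c(\xi,\eta)$ are leaves.
So, after continuing $\ab$ and translating $x$, we find an adapted chart where
\begin{equation}\label{bad}
h_3\ \text{ has a zero of order $p\geq1$ at $x=0$,}\quad\text{or}\quad
h_2=\mathrm{const}\cdot x .
\end{equation}
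In the second case we set $p=0$.

Every Killing field normalizes $\CC\xi$. Therefore it has the form
$$\varphi\,\pd_u+(\psi x+a)\,\pd_x+
\big(2\varepsilon v-\tfrac12\psi'x^2-a'x+b\big)\pd_v ,$$
where $\varphi,a,b$ are functions of $u$, $\varepsilon$ is a constant,
$\psi=\frac12\varphi'+\varepsilon$, and
\begin{equation}\label{kill}
(\psi x+a)h_1+2(\varphi'-\psi)h=\psi''x^2+2a''x-2b' .
\end{equation}
The third $x$-derivative of (\ref{kill}) is
$(\psi x+a)h_4+(2\varphi'+\psi)h_3=0$. With (\ref{bad}) it gives
$2\varphi'+(p+1)\psi=0$, and also $a=0$ if $p\geq1$. So $\varphi'$ and $\psi$
are fixed non-zero multiples of $\varepsilon$. For $p=0$, the second derivative
of (\ref{kill}) now gives $a=0$ too. The first derivative becomes
$$\psi\cdot\big(xh_2-(p+2)h_1\big)=0 .$$
We conclude that $\ab=\{\varepsilon=0\}$ is the centralizer of $\xi$, so it is
invariant under monodromy. Moreover $\kk=\ab$ unless $h_1$ is a monomial.

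The class $\bar\eta$ of $\eta$ modulo $\ell^\perp$ is a section of a flat twist
of $\nu^{-1}$, and $\nu$ is a flat twist of $H^2$. Hence, for $j\geq3$, the
product $h_j^2\,\bar\eta^{j+2}$ is an $\ab$-invariant twisted function, or
zero. Note also that a change of adapted charts is affine, and that it
multiplies $h_1$ by a constant.

Suppose that $h_1$ is not a monomial, so that $\kk=\ab$. By Lemma
\ref{twisted}, $h_3^2\bar\eta^5$ has no zeros. Thus the adapted charts cover
$X$, and $p=0$. Then $h_1$ is a multiple of $x^2-x_0^2$ with $x_0\neq0$. The
normalization $x_0=1$ determines $x$ up to sign. So $H^2$ is trivial, against
$\kappa(X)=-\infty$.

Hence $h_1$ is a multiple of $x^{j-1}$, with $j=p+3$. The twisted function
$h_j^2\bar\eta^{j+2}$ is locally constant, so again the adapted charts cover
$X$. We normalize them by $h=x^j$. The changes of charts are then
\begin{equation}\label{atlas}
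(u,x,v)\mapsto(\lambda u+a,\ \mu x,\ \lambda'v+b),\qquad
\lambda\lambda'=\mu^2,\quad\lambda^2\mu^{j-2}=1,
\end{equation}
with constant coefficients. If $x$ had no zeros, $dx/x$ would trivialize $H$.
So let $D_0$ be a component of the smooth compact surface $\{x=0\}$.

\begin{lem}\label{unit}
The monodromy $\mu$ along $D_0$ has modulus 1.
\end{lem}

\begin{proof}
The surface $D_0$ has an affine structure, and its tangent bundle is a sum of
two line bundles. By (\ref{atlas}) it carries the non-zero symmetric
differential $du^{j+2}dv^{j-2}$. A compact surface with split tangent bundle is
K\"ahler, a Hopf surface, or an Inoue surface of type $S_M$ \cite{bea},
\cite{ag}.

A Hopf surface has no symmetric differentials. Neither has $S_M$. Indeed, its
cotangent bundle is the sum of two flat line bundles, given by the eigenvalues
$\theta_1>1$ and $\theta_2\notin\R$ of a matrix $M\in SL(3,\Z)$. It has no
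curves and no holomorphic 1-forms, so a flat line bundle with a section has
trivial monodromy. A symmetric differential would therefore give
$\theta_1^m\theta_2^n=1$ with $n>0$. Then $\theta_2^n$ would be a double
eigenvalue of $M^n$. All eigenvalues of $M^n$ would be rational, hence equal to
$\pm1$, which is false.

So $D_0$ is K\"ahler with vanishing Chern classes, and it is finitely covered
by a torus. There $du=e^{\phi_1}\alpha_1$ and $dv=e^{\phi_2}\alpha_2$, where
$\alpha_1,\alpha_2$ are independent constant forms and the $d\phi_i$ are
constant. As $du$ and $dv$ are closed, $d\phi_i\in\CC\alpha_i$. As
$du^{j+2}dv^{j-2}$ is single-valued, $(j+2)d\phi_1+(j-2)d\phi_2=0$. So
$d\phi_1=d\phi_2=0$, and $\lambda=\lambda'=\mu^2=1$ on the torus.
\end{proof}

By Lemma \ref{unit}, $|x|$ is a well-defined function near $D_0$. For small
$\delta$, the set $W=\{0<|x|<\delta\}$ around $D_0$ is a union of compact
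leaves of the foliation $d\log|x|=0$ of $X^*:=\{x\neq0\}$. The vector field
$x\pd_x$ is globally defined by (\ref{atlas}). Its real flow preserves this
foliation and is transverse to it. The union of the images of $W$ under the
flow is saturated by leaves and by flow lines, so it is open and closed in the
connected manifold $X^*$. Hence the flow pushes every loop of $X^*$ into $W$.
It follows that $|\mu|=1$ on $\pi_1(X)$, and $|x|$ is a non-constant
plurisubharmonic function on $X$. This contradiction completes the proof of
Theorem \ref{t2}. \qed

\subsection{The classification}
Theorems \ref{t1} and \ref{t2} together give:

\begin{corr}\label{main}
Let $c$ be a non-flat holomorphic conformal structure on a compact complex
3-manifold $X$. Then a finite unramified covering of $(X,c)$ either carries a
holomorphic Riemannian metric representing $c$, or is a null torus bundle.
\end{corr}

The first class is described in \cite{d1}, \cite{dz}, and the second in the
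next section. We also obtain a holomorphic counterpart of the theorem of
Frances and Melnick \cite{fm2} on the Lichnerowicz conjecture for analytic
Lorentzian 3-manifolds.

\begin{corr}
If the automorphism group of a compact complex conformal 3-manifold preserves
no smooth volume form, then the conformal structure is flat.
\end{corr}

\begin{proof}
If $K_X$ is a torsion bundle, the volume form of total mass 1 given by a
trivializing pluricanonical form is invariant. In the other non-flat case, the
Iitaka fibration of $X$ is the fibration by tori over a hyperbolic orbifold
found in Section \ref{s5}. The product of the Poincar\'e area form and of the
normalized Haar measures of the general fibres is then smooth and invariant.
\end{proof}

\section{Examples}\label{s7}

\subsection{Null torus bundles}
Let $B$ be a compact curve of genus at least 2, and let $\Lambda\subset\CC^2$
be a lattice. Let $\rho:\pi_1(B)\to GL(2,\CC)$ be a representation preserving
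$\Lambda$. We denote by $\ab$ its local system and by $(E,\nabla)$ its flat
bundle.

\begin{prop}\label{exist}
A holomorphic line subbundle $L\subset E$ is the null direction of the fibres
of a null torus bundle with monodromy $\rho$ if and only if
\begin{equation}\label{cube}
L^3\simeq K_B\otimes(\det E)^2 .
\end{equation}
A null torus bundle is not conformally flat, and it is not locally homogeneous
on any open set.
\end{prop}

\begin{proof}
On a null torus bundle, $H$ is the pull-back of $(E/L)^{-1}$ by (\ref{flag}).
So (\ref{cube}) is the relation $H^3\simeq K_X$.

Conversely, assume (\ref{cube}) and put $\mathcal T:=S^2E\otimes L^{-1}$. The
discriminant is a conformal structure on this rank 3 bundle, whose null vectors
are the squares. The subbundle $E\simeq(L\cdot E)\otimes L^{-1}$ consists of
null planes, with null direction $L$. The quotient is
$(E/L)^2\otimes L^{-1}\simeq TB$. We get an extension
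$$0\to E\to\mathcal T\to TB\to0,\qquad\text{with class }\
e\in H^1(B,K_B\otimes E).$$

Given a cocycle $w=(w_{ij})$ of holomorphic sections of $E$, glue the pieces
$(E/\Lambda)|_{U_i}$ by the translations $w_{ij}$. This gives a compact torus
bundle $X_w\to B$. Its tangent bundle is the pull-back of the extension of $TB$
by $E$ defined by the cocycle $(\nabla w_{ij})$, compatibly with the action of
$\ab$. Consider the exact sequence
$$H^1(B,E)\stackrel{\nabla}{\longrightarrow}H^1(B,K_B\otimes E)
\longrightarrow H^2(B,\ab)\simeq H^0(B,\ab^*)^* .$$
Since $\deg L>0$, the bundle $E$ is not an extension of flat line bundles. So
$\rho$ is irreducible, and the last group vanishes. We can therefore choose $w$
with $[\nabla w]=e$. Then $TX_w$ is the pull-back of $\mathcal T$, and $X_w$ is
a null torus bundle.

As $\deg L>0$, the subbundle $L$ is not parallel. So $\ab$ is of type (b) in
Lemma \ref{pair}, and $s:=\tr C^2$ is not identically zero. It has zeros
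because $\kappa(X_w)=1$, and every conformal field preserves it. By Proposition
\ref{d3}, the conformal fields have no open orbit. The same argument applies to
any null torus bundle.
\end{proof}

\subsection{Double coverings of Shimura curves}
Condition (\ref{cube}) is restrictive, since $\rho$ has to preserve a lattice.
We satisfy it by means of the curves that carry the projective structures of
Jahnke and Radloff \cite{jr1}. Their 3-manifolds are families of abelian
surfaces with varying moduli, whereas here the fibre is constant and the base
is a ramified covering.

Let $\mathcal O$ be an order in an indefinite quaternion division algebra over
$\Q$. It is a lattice in $M_2(\R)$, which we identify with $\CC^2$ by sending
the matrix with columns $a,b$ to $a+ib$. Let $\Gamma\subset SL(2,\R)$ be a
torsion-free subgroup of finite index in the group of units of norm 1 of
$\mathcal O$. By left multiplication, $\Gamma$ acts $\CC$-linearly on $\CC^2$
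and preserves $\Lambda:=\mathcal O$. The quotient $B_0$ of the upper half-plane
by $\Gamma$ is a compact curve of genus at least 2. Its flat bundle $E_0$ has
trivial determinant. The vectors $(\tau,1)$, for $\tau$ in the half-plane, span
a line subbundle $L_0\subset E_0$ with $L_0^2\simeq K_{B_0}$.

Let $\alpha$ be a holomorphic 1-form on $B_0$ with simple zeros; a general one
has this property. We consider the smooth connected double covering
$$\pi:B:=\{t\in L_0\ |\ t^2=\alpha\}\longrightarrow B_0 .$$

\begin{thrm}\label{t3}
There is a null torus bundle $X$ over $B$ with fibre $\CC^2/\mathcal O$. No
holomorphic conformal structure on $X$, or on a finite unramified covering of
$X$, is flat, or even locally homogeneous on an open set.
\end{thrm}

\begin{proof}
Put $E:=\pi^*E_0$ and $L:=\pi^*L_0$. The ramification divisor of $\pi$ is the
divisor of the tautological section $t$ of $L$. So
$K_B\simeq\pi^*K_{B_0}\otimes L\simeq L^3$, which is (\ref{cube}), and
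Proposition \ref{exist} gives $X$. Every finite unramified covering of $X$ has
Kodaira dimension 1. By Theorem \ref{t1}, any conformal structure on it is
finitely covered by a null torus bundle, and we conclude by Proposition
\ref{exist}.
\end{proof}

\obs These manifolds are not K\"ahler, in agreement with \cite{jr2}. A K\"ahler
class would give a $\rho$-invariant Hermitian metric on $\CC^2$, and a unitary
flat bundle has no subbundle of positive degree.

\subsection{The other cases}\label{ss73}
Compact quotients of $SL(2,\CC)$ and of the complex Heisenberg group, with a
generic left-invariant metric, are non-flat examples for Theorem \ref{t1}(i),
by (\ref{milnor}). Theorem \ref{t2} applies to the quadric and to Hopf
3-manifolds. It also applies to the equivariant compactifications of quotients
of $SL(2,\CC)$ by convex cocompact Kleinian groups \cite{gui}, which are
quotients of open subsets of the quadric. A list of the flat structures of
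negative Kodaira dimension would have to contain all of these.

\begin{thebibliography}{99}

\bibitem{am} A. M. Amores, \emph{Vector fields of a finite type
$G$-structure}, J. Differential Geom. 14 (1979), 1--6.

\bibitem{ag} V. Apostolov, M. Gualtieri, \emph{Generalized K\"ahler manifolds,
commuting complex structures, and split tangent bundles}, Comm. Math. Phys. 271
(2007), 561--575.

\bibitem{bhpv} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact
complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{bea} A. Beauville, \emph{Complex manifolds with split tangent bundle},
in: Complex analysis and algebraic geometry, de Gruyter, 2000, 61--70.

\bibitem{bel} F. A. Belgun, \emph{On the Weyl tensor of a self-dual complex
4-manifold}, arXiv preprint, February 2000.

\bibitem{bm} I. Biswas, B. McKay, \emph{Holomorphic Cartan geometries and
rational curves}, Complex Manifolds 3 (2016); arXiv:1005.1472.

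\bibitem{cm} M. Corr\^ea, A. Massarenti, \emph{Log-conformal projective
manifolds}, arXiv:2604.16215.

\bibitem{d1} S. Dumitrescu, \emph{Homog\'en\'eit\'e locale pour les m\'etriques
riemanniennes holomorphes en dimension 3}, Ann. Inst. Fourier 57 (2007),
739--773.

\bibitem{d2} S. Dumitrescu, \emph{Killing fields of holomorphic Cartan
geometries}, Monatsh. Math. 161 (2010); arXiv:0902.2193.

\bibitem{dm} S. Dumitrescu, B. McKay, \emph{Affine connections on complex
manifolds of algebraic dimension zero}, arXiv:1508.00373.

\bibitem{dz} S. Dumitrescu, A. Zeghib, \emph{Global rigidity of holomorphic
Riemannian metrics on compact complex 3-manifolds}, Math. Ann. 345 (2009),
53--81.

\bibitem{ev} H. Esnault, E. Viehweg, \emph{Lectures on vanishing theorems},
Birkh\"auser, 1992.

\bibitem{fm1} C. Frances, K. Melnick, \emph{Formes normales pour les champs
conformes pseudo-riemanniens}, Bull. Soc. Math. France 141 (2013), 377--421.

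\bibitem{fm2} C. Frances, K. Melnick, \emph{The Lorentzian Lichnerowicz
conjecture for real-analytic, three-dimensional manifolds}, J. Reine Angew.
Math. 803 (2023).

\bibitem{gr} M. Gromov, \emph{Rigid transformations groups}, in: G\'eom\'etrie
diff\'erentielle, Travaux en Cours 33, Hermann, 1988, 65--139.

\bibitem{gui} A. Guillot, \emph{Sur les \'equations d'Halphen et les actions de
$SL_2(\CC)$}, Publ. Math. IH\'ES 105 (2007), 221--294.

\bibitem{hm} J.-M. Hwang, N. Mok, \emph{Uniruled projective manifolds with
irreducible reductive $G$-structures}, J. Reine Angew. Math. 490 (1997),
55--64.

\bibitem{jr1} P. Jahnke, I. Radloff, \emph{Threefolds with holomorphic normal
projective connections}, Math. Ann. 329 (2004), 379--400.

\bibitem{jr2} P. Jahnke, I. Radloff, \emph{Projective threefolds with
holomorphic conformal structure}, Internat. J. Math. 16 (2005), 595--607.

\bibitem{jr3} P. Jahnke, I. Radloff, \emph{Projective manifolds modeled after
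hyperquadrics}, arXiv:1502.07843.

\bibitem{ko} S. Kobayashi, T. Ochiai, \emph{Holomorphic structures modeled
after hyperquadrics}, T\^ohoku Math. J. 34 (1982), 587--629.

\bibitem{kon} T. Kobayashi, K. Ono, \emph{Note on Hirzebruch's proportionality
principle}, J. Fac. Sci. Univ. Tokyo 37 (1990), 71--87.

\bibitem{leb} C. LeBrun, \emph{$\mathcal H$-space with a cosmological
constant}, Proc. Roy. Soc. London A 380 (1982), 171--185.

\bibitem{mil} J. Milnor, \emph{Curvatures of left invariant metrics on Lie
groups}, Adv. Math. 21 (1976), 293--329.

\bibitem{pe} V. Pecastaing, \emph{On two theorems about local automorphisms of
geometric structures}, Ann. Inst. Fourier 66 (2016), 175--208.

\bibitem{ye} Y.-G. Ye, \emph{Extremal rays and null geodesics on a complex
conformal manifold}, Internat. J. Math. 5 (1994), 141--168.

\end{thebibliography}

\end{document}
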